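\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Hom{\operatorname{Hom}}
\newcommand{\op}[1]{\|#1\|_{\mathrm{op}}}

\begin{document}

\title{\Large\bf The isomorphism problem for finitely presented commutative semigroups is EXPSPACE-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Finitely presented commutative semigroups are the algebraic structures underlying reversible reaction networks, reversible Petri nets and binomial ideals. Their word problem has been known to be EXPSPACE-complete since 1982. Their isomorphism problem is decidable by the work of Taitslin and of Grunewald and Segal, but this solution passes through the theory of arithmetic groups and leaves the complexity undetermined. In this paper we prove that the isomorphism problem is EXPSPACE-complete. Two presentations with $n$ generators and total binary length $\ell$ can be compared in space $2^{O(n)}\ell^{O(1)}$. This bound is polynomial for fixed $n$, even though an isomorphism may then require exponentially many digits. Our procedure divides the relevant homomorphisms into finitely many families, each described by linear equations over the integers. It searches each family by walking through lattices of bounded size in a semisimple algebra, without ever storing the isomorphism. The same method shows that simultaneous conjugacy of integer matrices is in PSPACE when the dimension is part of the input.
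\end{abstract}

\section{Introduction}\label{sec:intro}

Many discrete systems consist of indistinguishable objects of finitely many types, together with reversible rules for exchanging one collection of objects for another. Reversible chemical reaction networks and reversible Petri nets are familiar instances. If states that can be converted into each other are identified, then the states of such a system form a commutative monoid under addition. By R\'edei's theorem every finitely generated commutative monoid arises in this way \cite{Redei}. Quite different sets of rules can define the same monoid, and it is a basic algorithmic task to recognize when this happens.

To make the task precise, call a vector $a\in\N_0^n$ a \emph{word} in the generators $x_1,\dots,x_n$. A \emph{presentation} is a list of relations
\begin{equation}\label{eq:pres}
u_r=v_r,\qquad r=1,\dots,K,
\end{equation}
whose sides are words. A \emph{step} replaces a word $c+u_r$ by $c+v_r$, or conversely, where $c$ is any word. A sequence of steps is a \emph{derivation}, and we write $a\sim b$ if there is a derivation from $a$ to $b$. The monoid defined by \eqref{eq:pres} is $M=\N_0^n/\!\sim$. The \emph{word problem} asks whether $a\sim b$, and the \emph{isomorphism problem} asks whether two presentations define isomorphic monoids. If all the sides in \eqref{eq:pres} are nonzero, then the presentation also defines a semigroup, and $M$ is this semigroup with a new identity adjoined. Two such semigroups are isomorphic exactly when the corresponding monoids are, so an algorithm for monoids covers both cases.

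The word problem was solved by Mal'cev \cite{Malcev}, and Mayr and Meyer \cite{MM} proved that it is EXPSPACE-complete. Deciding whether two presentations on the \emph{same} generators give the same class of a word is also EXPSPACE-complete \cite{Huynh,KM}. The isomorphism problem has been more resistant, because an isomorphism need not send generators to generators. After treating small numbers of generators \cite{Tai67}, Taitslin \cite{Tai74} showed that it is recursively equivalent to the conjugacy problem for tuples of integer matrices. That problem was solved by Sarkisyan \cite{Sarkisyan} and by Grunewald and Segal \cite{GS}. These results establish decidability without a bound on the resources needed. Indeed, Boyle and Steinberg \cite{BS} remark that the general orbit algorithm of \cite{GS} had not been proved to be primitive recursive.

Better algorithms have since been found for special cases of the matrix problem. Eick, Hofmann and O'Brien \cite{EHO} give a practical method for the conjugacy of a single pair of matrices. Bley, Hofmann and Johnston \cite{BHJ} reduce the isomorphism of lattices over an order to standard problems in number theory, assuming that the semisimple quotient of the ambient algebra is a product of matrix algebras over fields. A quantum algorithm under a similar assumption appears in \cite{Huff}. Such an assumption cannot be made for arbitrary tuples of matrices, or for arbitrary commutative monoids. We are not aware of any published complexity upper bound for the isomorphism problem of commutative semigroups.

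The goal of this paper is to determine the complexity of this problem. Our main result, Theorem \ref{thm:main}, shows that it is \emph{EXPSPACE-complete}, and that it can be solved in space $2^{O(n)}\ell^{O(1)}$ for presentations with $n$ generators and binary length $\ell$. The lower bound is a short deduction from \cite{MM}. The substance lies in the upper bound, which cannot be obtained by guessing an isomorphism and checking it. Already with twelve generators, the shortest isomorphism can have a number of digits that is exponential in $\ell$ (see Section \ref{ex:pell}).

Our approach has two parts. In the first part we group together the elements of $M$ that divide each other. Within each such class certain generators can be added and removed freely, and the class is a copy of a finitely generated abelian group, its Sch\"utzenberger group (see \cite{Grillet}). We show that an isomorphism sends each generator into the class of a short word. Once these classes are fixed, the homomorphisms are the integer solutions of a linear system. Passing from semigroups to integer linear algebra is also the theme of \cite{Tai74}. What we need in addition is that the system involves only $n$ of these groups on each side, and can be computed in exponential space.

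In the second part we decide whether the linear system has an invertible solution. For this we replace a candidate solution, which may be huge, by a lattice that has a short description. This follows the idea of walking through reduced ideals, used for number fields by Shanks \cite{Shanks} and by Buchmann and Williams \cite{BW}. Our algebras are noncommutative and have zero divisors, so lattices can degenerate during the walk. We prevent this by rescaling them along a flag of right ideals, in the spirit of the well-rounded retraction of Ash \cite{Ash}. The resulting bounds are polynomial in the dimension as well as in the number of digits, and the algorithm never has to decompose the algebra.

Section \ref{sec:prelim} collects the facts about monoids and polynomial ideals that we use. The two parts of the method are developed in Sections \ref{sec:hom} and \ref{sec:coset}, and the resulting procedures are listed in Section \ref{sec:alg}. Section \ref{sec:ex} contains two examples and Section \ref{sec:concl} some closing remarks. The geometric statement behind the walk is proved in the Appendix.

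\section*{Notation}

We write $\N_0$ for the nonnegative integers and $e_i$ for the word consisting of the single letter $x_i$. The \emph{length} $|a|$ of a word is the sum of its entries. A word is also used as a name for the element of $M$ that it represents. For $F\subset\{1,\dots,n\}$, the sets $\N_0^F$ and $\Z^F$ consist of the vectors in $\N_0^n$ and $\Z^n$ that vanish outside $F$. Objects attached to a second monoid $M'$ carry a prime.

By adding generators that are set equal to $0$, we assume that the presentations of $M$ and $M'$ both have $n\geq1$ generators. Their total length, with integers written in binary, is $\ell$. We let $D\geq2$ be the least integer that bounds $K$, $K'$ and the lengths of all sides of relations. Thus $\log D=O(\ell)$. The Euclidean norm is $\|\cdot\|$. Rings and algebras are associative and have an identity.

\section{Preliminaries}\label{sec:prelim}

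\subsection{The divisibility relation and its classes}

For $a,b\in M$ write $a\preceq b$ if $b=a+c$ for some $c\in M$. Write $a\asymp b$ if $a\preceq b$ and $b\preceq a$. The relation $\asymp$ is a congruence and it is preserved by homomorphisms. We denote the class of $a$ by $H(a)$, and we define
\begin{align*}
F(a)&=\{i: a+x_i\preceq a\},\\
L(a)&=\{p-q: p,q\in\N_0^{F(a)}\text{ and } a+p=a+q\text{ in }M\}.
\end{align*}
The following description of $H(a)$ is classical (see \cite{Grillet}), and we include its short proof.

\begin{lemma}\label{lem:classes}
Let $a,b\in M$.
\begin{itemize}
\item[(A)] If $a\preceq b$ then $F(a)\subset F(b)$.
\item[(B)] For $i\in F(a)$, translation by $x_i$ permutes $H(a)$. These permutations define a transitive action $(c,z)\mapsto c\oplus z$ of $\Z^{F(a)}$ on $H(a)$, in which every point has stabilizer $L(a)$.
\item[(C)] For $z\in\Z^{F(a)}$ and $z'\in\Z^{F(b)}$ we have $(a\oplus z)+(b\oplus z')=(a+b)\oplus(z+z')$.
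\end{itemize}
\end{lemma}

\begin{proof}
If $i\in F(a)$ then $a+x_i+c=a$ for some $c$. Hence $b+x_i+c=b$ whenever $a\preceq b$. This proves (A), and it shows that the translations by $x_i$ and by $c$ are mutually inverse maps of $H(a)$ to itself.

Every element of $H(a)$ has the form $a+p$ for a word $p$. Each letter $x_i$ of $p$ satisfies $a+x_i\preceq a+p\preceq a$, so $p\in\N_0^{F(a)}$. The action is therefore transitive. The stabilizer of $a$ is $L(a)$ by definition, and all stabilizers agree because the group is abelian.

For (C) write $z=p-q$ and $z'=p'-q'$, with $p,q\in\N_0^{F(a)}$ and $p',q'\in\N_0^{F(b)}$. Both sides lie in $H(a+b)$, and both become $a+b+p+p'$ when $q+q'$ is added. Translation by $q+q'$ is injective on $H(a+b)$ by (A) and (B).
\end{proof}

Consequently the abelian group
\[
G(a)=\Z^{F(a)}/L(a)
\]
depends only on the class $H(a)$, on which it acts freely and transitively.

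\subsection{Bounds from polynomial ideals}

For a congruence $\approx$ on $\N_0^n$, let $\mathfrak a(\approx)\subset\Q[X_1,\dots,X_n]$ be the ideal spanned by the binomials $X^p-X^q$ with $p\approx q$. A polynomial belongs to this ideal exactly when its coefficients sum to zero over each class of $\approx$. In particular the ideal determines the congruence. The ideal $\mathfrak a=\mathfrak a(\sim)$ is generated by the $K$ binomials $X^{u_r}-X^{v_r}$. A first consequence is the well-known Hopf property.

\begin{lemma}\label{lem:hopf}
Every surjective endomorphism $\eta$ of $M$ is injective.
\end{lemma}

\begin{proof}
By Hilbert's basis theorem, $\eta^j$ and $\eta^{j+1}$ have the same kernel congruence for some $j$. Suppose that $\eta(a)=\eta(b)$, and write $a=\eta^j(a_0)$ and $b=\eta^j(b_0)$. Then $\eta^{j+1}(a_0)=\eta^{j+1}(b_0)$, and so $a=b$.
\end{proof}

We use two published degree bounds. Let $f_1,\dots,f_w$ be rational polynomials in $v$ variables, of degree at most $\delta$, where $\delta\geq2$.
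\begin{itemize}
\item If $f$ lies in the ideal $(f_1,\dots,f_w)$, then $f=\sum_i g_if_i$ with $\deg g_i\leq\deg f+(w\delta)^{2^v}$. This is Hermann's bound, in the form proved in the appendix of \cite{MM}.
\item For every monomial order, this ideal has a Gr\"obner basis of degree at most $2(\delta^2/2+\delta)^{2^{v-1}}$. This is Dub\'e's bound \cite{Dube}.
\end{itemize}

\begin{lemma}\label{lem:bounds}
Let $s\geq D$ and $B=(2s)^{2^{n+1}}$. Let $a,b$ be words of length at most $s$.
\begin{itemize}
\item[(A)] If $a\sim b$, then there is a derivation from $a$ to $b$ through words of length at most $B$.
\item[(B)] If $a\preceq b$, then $b\sim a+c$ for a word $c$ with $|c|\leq B$.
\item[(C)] The group $L(a)$ is generated by the vectors $p-q$ with $p,q\in\N_0^{F(a)}$, $a+p\sim a+q$ and $|p|,|q|\leq B$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (A) is the argument of \cite{MM}. By Hermann's bound, $X^a-X^b$ is a linear combination of binomials that represent single steps between words of length at most $2s+s^{2^{n+1}}\leq B$. Sum the coefficients over all words that can be reached from $a$ by such steps. The sum is zero, so $b$ is one of these words.

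For (B), note that $X^b\in\mathfrak a+(X^a)$. Hence $X^b-gX^a\in\mathfrak a$ for some $g$ of degree at most $s+(2s^2)^{2^n}\leq B$. Summing the coefficients over the $\sim$-class of $b$, we see that this class contains the exponent of a monomial of $gX^a$.

For (C), define a congruence by letting $p\approx q$ if $a+p\sim a+q$. Then
\[
X^a\,\mathfrak a(\approx)=\mathfrak a\cap(X^a)=\big(Y\mathfrak a+((1-Y)X^a)\big)\cap\Q[X_1,\dots,X_n],
\]
where $Y$ is a new variable. Dub\'e's bound, applied to an order that eliminates $Y$, shows that $\mathfrak a(\approx)$ is generated in degree at most $2((s+1)^2/2+s+1)^{2^n}\leq B$. Each such generator is a linear combination of binomials $X^p-X^q$ with $p\approx q$ and $|p|,|q|\leq B$. These short pairs therefore generate the congruence $\approx$.

Now $\N_0^{F(a)}$ is the set of words that are invertible modulo $\approx$, so it is a union of classes of $\approx$. A derivation by short pairs between two words of $\N_0^{F(a)}$ thus stays in $\N_0^{F(a)}$, and it only uses pairs from this set. Adding up the differences along the derivation proves (C).
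\end{proof}

\subsection{Computations with words and lattices}

We use Savitch's theorem \cite{Savitch}, by which a nondeterministic computation in space $\Sigma\geq\log\ell$ can be simulated deterministically in space $O(\Sigma^2)$. We also use that Hermite and Smith normal forms, and hence all integer solutions of a linear system, can be computed in polynomial time \cite{KB}. Finitely generated abelian groups are given by relation matrices, and their homomorphisms by integer matrices.

\begin{proposition}\label{prop:compute}
For words $a,b$ of length at most $s$, where $s\geq D$, the following tasks can be done in space polynomial in $2^n$, $\ell$ and $\log s$, with outputs of size bounded in the same way: deciding $a\sim b$; deciding $a\preceq b$ and finding $c$ with $b\sim a+c$; computing $F(a)$ and generators of $L(a)$.
\end{proposition}

\begin{proof}
To decide $a\sim b$, guess the derivation in Lemma \ref{lem:bounds}(A) one word at a time, and apply Savitch's theorem. To decide $a\preceq b$, run this test for every $c$ with $|c|\leq B$. This also yields $F(a)$.

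For $L(a)$, run through the pairs in Lemma \ref{lem:bounds}(C), and keep a difference $p-q$ only if it enlarges the lattice generated so far. The rank increases at most $n$ times. Every other enlargement at least halves the covolume of the lattice in its span, and this covolume lies between $1$ and $(2B)^n$. Hence only $O(n^2\log B)$ vectors are kept.
\end{proof}

\section{Computing the homomorphisms between two monoids}\label{sec:hom}

We describe the candidates for an isomorphism in two steps. First we restrict the classes into which the generators can be mapped. Then we find all homomorphisms that respect a given choice of classes.

\subsection{Identifying the classes of the generators}

Call $b$ a \emph{strict divisor} of $a$ if $b\preceq a$ and $b\not\asymp a$. An element $a$ is \emph{decomposable} if it is $\asymp$-equivalent to a sum, possibly empty, of strict divisors of $a$. Otherwise it is \emph{indecomposable}. Isomorphisms preserve these properties.

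\begin{lemma}\label{lem:short}
Every indecomposable element is $\asymp$-equivalent to a generator. Every generator is $\asymp$-equivalent to a sum of at most $D^n$ indecomposable generators.
\end{lemma}

\begin{proof}
Write an indecomposable element as a sum of generators. They all divide it and they cannot all be strict divisors, which proves the first claim.

Let $\rho(i)$ be the number of generators that are strict divisors of $x_i$. We prove the second claim with the bound $D^{\rho(i)}$, by induction on $\rho(i)$. There is nothing to prove if $x_i$ is indecomposable. Otherwise $x_i\asymp w$ for a word $w$ all of whose letters are strict divisors of $x_i$. Since $x_i\preceq w$, there is a derivation from $w$ to a word that contains $x_i$. Every letter occurring in this derivation divides $x_i$.

Consider the first step that produces a letter which is not a strict divisor of $x_i$. It replaces one side $u$ of a relation by the other side $v$. All letters of $u$ are strict divisors of $x_i$, while $v$ has a letter in $H(x_i)$. Therefore
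\[
x_i\preceq v\sim u\preceq w\preceq x_i,
\]
and so $x_i\asymp u$. The word $u$ has at most $D$ letters $x_j$, and each satisfies $\rho(j)<\rho(i)$. Applying the induction hypothesis to these letters completes the proof.
\end{proof}

\begin{definition}
A \emph{template} from $M$ to $M'$ consists of words $w_1,\dots,w_n$ of $M'$ and words $a_1,\dots,a_n$ of $M$, all of length at most $D^n$, such that the matrix $W$ with columns $w_1,\dots,w_n$ satisfies
\begin{equation}\label{eq:template}
Wu_r\asymp Wv_r\quad(r=1,\dots,K)\qquad\text{and}\qquad Wa_j\asymp x'_j\quad(j=1,\dots,n)
\end{equation}
in $M'$. We let $\Hom_W$ be the set of homomorphisms $\varphi:M\to M'$ with $\varphi(x_i)\asymp w_i$ for all $i$.
\end{definition}

\begin{lemma}\label{lem:template}
Every isomorphism $f:M\to M'$ belongs to $\Hom_W$ for some template.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:short}, $f(x_i)$ is $\asymp$-equivalent to a sum of at most $D^n$ indecomposable elements of $M'$, and each of these is equivalent to a generator. Hence $f(x_i)\asymp w_i$ for a word with $|w_i|\leq D^n$. In the same way $f^{-1}(x'_j)\asymp a_j$ with $|a_j|\leq D^n$. Since $f(u)\asymp Wu$ for every word $u$, the conditions \eqref{eq:template} hold.
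\end{proof}

\subsection{Describing the homomorphisms with a given template}\label{sec:linear}

Fix a template. By Lemma \ref{lem:classes}(B), any choice of images for the $x_i$ in the classes $H'(w_i)$ can be written as
\begin{equation}\label{eq:support}
x_i\mapsto w_i\oplus z_i,\qquad z_i\in\Z^{F'(w_i)}.
\end{equation}
Let $Z$ be the matrix with columns $z_1,\dots,z_n$. By Lemma \ref{lem:classes}(C), a word $u$ is then sent to $Wu\oplus Zu$. For each relation choose a word $c_r$ such that $Wv_r=Wu_r+c_r$ in $M'$. Because $Wu_r\asymp Wv_r$, this word is supported in $F'(Wu_r)$. Thus $v_r$ is sent to $Wu_r\oplus(c_r+Zv_r)$. It follows that \eqref{eq:support} defines a homomorphism if and only if
\begin{equation}\label{eq:linear}
Z(u_r-v_r)-c_r\in L'(Wu_r),\qquad r=1,\dots,K.
\end{equation}
So $\Hom_W$ is parametrized by the solutions of a linear system over $\Z$.

Let $\varphi$ be the homomorphism given by a solution $Z$, and let $a$ be a word. If $i\in F(a)$, then applying $\varphi$ to $a+x_i\preceq a$ gives $Wa+w_i\preceq Wa$. This implies that $w_i$ is supported in $F'(Wa)$. It also gives $w_i\preceq Wa$, so that $F'(w_i)\subset F'(Wa)$. Hence $W+Z$ maps $\Z^{F(a)}$ into $\Z^{F'(Wa)}$. For $b\in H(a)$ and $i\in F(a)$, Lemma \ref{lem:classes}(C) gives $\varphi(b+x_i)=\varphi(b)\oplus(w_i+z_i)$. Since the $e_i$ generate $\Z^{F(a)}$, we obtain
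\begin{equation}\label{eq:induced}
\varphi(b\oplus z)=\varphi(b)\oplus(W+Z)z\qquad\text{for all } b\in H(a),\ z\in\Z^{F(a)}.
\end{equation}
In particular $W+Z$ maps $L(a)$ into $L'(Wa)$, and it induces a homomorphism $G(a)\to G'(Wa)$. As the actions are free, this homomorphism is determined by $\varphi$ through \eqref{eq:induced}.

Taking the direct sum over $a=a_1,\dots,a_n$ gives a homomorphism
\[
\varphi_*:A\to A',\qquad A=\bigoplus_{j=1}^nG(a_j),\qquad A'=\bigoplus_{j=1}^nG'(x'_j).
\]
It depends affinely on $Z$. Therefore the set
\begin{equation}\label{eq:coset}
\mathcal C=\{\varphi_*:\varphi\in\Hom_W\}
\end{equation}
is either empty or a coset $h_0+\Z h_1+\dots+\Z h_\mu$ in $\Hom(A,A')$. Asking whether an arbitrary coset contains an isomorphism amounts to a nonlinear Diophantine equation. The cosets that matter to us have an additional property.

\begin{definition}\label{def:principal}
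Let $A,A'$ be finitely generated abelian groups. A coset $\mathcal C\subset\Hom(A,A')$ is \emph{principal} if it contains an isomorphism $f$ such that $f^{-1}\mathcal C$ is closed under composition.
\end{definition}

\begin{proposition}\label{prop:reduction}
The templates and their cosets \eqref{eq:coset} can be listed one at a time in space $2^{O(n)}\ell^{O(1)}$, and each coset has a description of this size. Moreover:
\begin{itemize}
\item[(A)] If one of these cosets contains an isomorphism, then there is a surjective homomorphism $M\to M'$.
\item[(B)] If $M\cong M'$, then one of these cosets is principal.
\end{itemize}
\end{proposition}

\begin{proof}
All words in \eqref{eq:template} have length at most $D^{2n}$. By Proposition \ref{prop:compute} we can therefore check \eqref{eq:template}, and compute $A$, $A'$ and the system \eqref{eq:support}--\eqref{eq:linear}, within the stated bound. Solving the system takes time polynomial in its size.

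If $\varphi_*$ is an isomorphism, then \eqref{eq:induced} shows that $\varphi$ maps $H(a_j)$ onto $H'(x'_j)$ for each $j$. The image of $\varphi$ then contains all the generators of $M'$, which proves (A).

For (B), take an isomorphism $f$ and a template with $f\in\Hom_W$. Let $E$ be the monoid of endomorphisms $\eta$ of $M$ such that $\eta(a)\asymp a$ for all $a$. It is enough to check this condition on generators, so $\Hom_W=fE$. Since $f$ maps each $H(a_j)$ bijectively onto $H'(x'_j)$, the map $f_*$ is an isomorphism. For $\eta\in E$ put $\eta_*=f_*^{-1}(f\eta)_*$. By \eqref{eq:induced}, the restriction of $\eta_*$ to $G(a_j)$ is the unique map with
\[
\eta(b\oplus z)=\eta(b)\oplus\eta_*(z)\qquad\text{for all } b\in H(a_j),\ z\in G(a_j).
\]
Uniqueness gives $(\eta\eta')_*=\eta_*\eta'_*$. Hence $f_*^{-1}\mathcal C=\{\eta_*:\eta\in E\}$ is closed under composition.
\end{proof}

\section{Identifying the cosets that contain an isomorphism}\label{sec:coset}

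In this section $A$ and $A'$ are arbitrary finitely generated abelian groups, and the input is a coset $\mathcal C=h_0+\Z h_1+\dots+\Z h_\mu$ in $\Hom(A,A')$. Until Section \ref{sec:main}, the word ``polynomial'' refers to the length of this input. We construct a test that accepts every principal coset and rejects every coset without an isomorphism. By Proposition \ref{prop:reduction}, its behavior on other cosets is irrelevant.

\subsection{Reduction to a lattice in a semisimple algebra}\label{sec:prep}

We prepare the input in three steps.

\medskip\noindent\emph{Step 1.}
Let $P\subset\Hom(A\times\Z,A'\times\Z)$ be the group generated by the diagonal maps $(h_0,1)$ and $(h_1,0),\dots,(h_\mu,0)$. An isomorphism in $P$ has last component $\pm1$, so up to sign it is $(h,1)$ with $h\in\mathcal C$. Thus $P$ contains an isomorphism exactly when $\mathcal C$ does.

Reject if $A\times\Z$ and $A'\times\Z$ have different ranks. Otherwise identify their quotients by torsion with $\Z^m$, where $m\geq1$. Each $p\in P$ then induces an integer $m\times m$ matrix $\bar p$. The map $p$ is an isomorphism if and only if $|\det\bar p|=1$ and $p$ is a bijection between the torsion subgroups. Let $q$ be the order of the torsion subgroup of $A'$. The second condition depends only on $p$ modulo $qP$.

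\medskip\noindent\emph{Step 2.}
Search for $h\in P$ with $\det\bar h\neq0$, and reject if there is none. The determinant has degree at most $m$ in the coefficients of the generators of $P$, so it suffices to try coefficients in $\{0,\dots,m\}$. Put $d=|\det\bar h|$. Let $\mathcal A$ be the rational span of the matrices $\bar h^{-1}\bar p$ with $p\in P$. It contains the identity matrix. Reject unless it is closed under multiplication.

\medskip\noindent\emph{Step 3.}
Compute the radical of $\mathcal A$. In characteristic zero this is the kernel of the form $\operatorname{tr}(xy)$ on $\mathcal A$, by Dickson's criterion. The quotient $S$ of $\mathcal A$ by its radical is a semisimple algebra, of some dimension $k$ with $1\leq k\leq m^2$. The radical acts as zero on the composition factors of the $\mathcal A$-module $\Q^m$. Hence the determinant descends to a multiplicative map $\Delta:S\to\Q$, homogeneous of degree $m$.

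Let $\theta(p)\in S$ be the class of $\bar h^{-1}\bar p$, and put $I=\theta(P)$. This is a lattice of full rank in $S$ that contains $1$, and
\begin{equation}\label{eq:det}
d\,|\Delta(\theta(p))|=|\det\bar p|\in\Z\qquad\text{for all }p\in P.
\end{equation}
Use a basis of $I$ to identify $S$ with $\Q^k$ and $I$ with $\Z^k$. Finally compute an integer $\kappa$ such that
\begin{equation}\label{eq:kappa}
\kappa\geq\max\{2,k,d,\|1\|\}\qquad\text{and}\qquad\|xy\|\leq\kappa\|x\|\|y\|\quad\text{for all }x,y\in S.
\end{equation}
For the second condition it is enough that $\kappa$ exceed the sum of the absolute values of the structure constants.

\medskip
The search for $h$ takes polynomial space, and all the other operations are linear algebra in polynomial time. In particular the structure constants of $S$ and the numbers $d,q,\kappa$ have polynomially many digits, and $\Delta$ can be evaluated in polynomial time.

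Call $\alpha\in I$ \emph{admissible} if there is a $p\in P$ that is bijective on the torsion subgroups and satisfies $\theta(p)\equiv\alpha\pmod{qI}$. This depends only on $\alpha$ modulo $qI$. It can be tested in polynomial space by trying all $p$ with coefficients in $\{0,\dots,q-1\}$.

\begin{lemma}\label{lem:prep}
\begin{itemize}
\item[(A)] If the preparation does not reject, and some admissible $\alpha\in I$ satisfies $d|\Delta(\alpha)|=1$, then $\mathcal C$ contains an isomorphism.
\item[(B)] If $\mathcal C$ is principal, then the preparation does not reject, and there is an admissible $\alpha_*\in I$, invertible in $S$, such that $d|\Delta(\alpha_*)|=1$ and
\begin{equation}\label{eq:order}
d\,I\cdot I\subset I,\qquad dI\subset\alpha_*^{-1}I\subset I.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
For (A), let $p$ witness admissibility and write $\theta(p)=\alpha+q\theta(p')$. Then $p-qp'$ is bijective on torsion. Its matrix has determinant $\pm1$ by \eqref{eq:det}, so it is an isomorphism.

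For (B), take the isomorphism in Definition \ref{def:principal}, extend it by the identity on $\Z$, and call the result $f\in P$. The group $f^{-1}P$ is additively generated by a set that contains the identity and is closed under composition. It is therefore a ring. Let $\Lambda$ be its image in the $m\times m$ integer matrices.

Step 2 finds an element $h$, because $\det\bar f=\pm1$. We have $\bar h=\bar fa$ with $a\in\Lambda$ and $|\det a|=d$. The matrices $\bar h^{-1}\bar p$ form the set $a^{-1}\Lambda$. The Cayley--Hamilton theorem gives $da^{-1}\in\Z[a]\subset\Lambda$, and so
\[
d\,a^{-1}\Lambda\subset\Lambda\subset a^{-1}\Lambda.
\]
Thus $\mathcal A=\Q\Lambda$ is an algebra. Let $O$ be the image of $\Lambda$ in $S$, and let $\alpha_*=\theta(f)$, which is the class of $a^{-1}$. Then $I=\alpha_*O$ and $dI\subset O\subset I$. Also $I\cdot dI\subset\alpha_*O\cdot O=I$. This proves \eqref{eq:order}. The other two properties of $\alpha_*$ hold because $f$ is an isomorphism.
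\end{proof}

\subsection{Walking through lattices of bounded size}\label{sec:walk}

The element $\alpha_*$ may be too large to store, but \eqref{eq:order} shows that the lattice $\alpha_*^{-1}I$ has a short description. The next proposition connects $I$ to this lattice by short moves, through lattices that also have short descriptions. Note that $dI\subset\alpha^{-1}I$ for every invertible $\alpha\in I$, by the first inclusion in \eqref{eq:order}.

\begin{proposition}\label{prop:walk}
Let $S$ be a semisimple algebra with underlying space $\Q^k$, and suppose that $I=\Z^k$ contains its identity. Let $d,\kappa$ be positive integers and let $\alpha_*\in I$ be invertible in $S$. Assume \eqref{eq:kappa} and \eqref{eq:order}, and put $\Theta=\kappa^{48k^3}$. Then there is a finite sequence $1=\alpha_0,\alpha_1,\dots,\alpha_{N+1}=\alpha_*$ of elements of $I$, all invertible in $S$, such that
\[
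[\alpha_i^{-1}I:dI]\leq\Theta\quad(0\leq i\leq N+1)\qquad\text{and}\qquad\|\alpha_i^{-1}\alpha_{i+1}\|\leq\Theta\quad(0\leq i\leq N).
\]
\end{proposition}

\begin{proof}
See the Appendix.
\end{proof}

For an invertible $\alpha\in I$, define its \emph{record} to be the triple $(J,\delta,\psi)$ given by
\[
J=\alpha^{-1}I,\qquad\delta=\Delta(\alpha),\qquad\psi:J\to I/qI,\quad\psi(x)=\alpha x+qI.
\]
We store $J$ by its basis in Hermite normal form, and $\psi$ by its values on this basis. Since $1\in J$ and $\psi(1)=\alpha+qI$, the record tells us whether $\alpha$ is admissible and whether $d|\Delta(\alpha)|=1$. If $y\in J$ is invertible, then $\alpha y\in I$, and the record of $\alpha y$ is
\begin{equation}\label{eq:update}
\big(y^{-1}J,\ \delta\,\Delta(y),\ x\mapsto\psi(yx)\big).
\end{equation}
It can be computed in polynomial time from $y$ and the old record, with no knowledge of $\alpha$.

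\begin{lemma}\label{lem:size}
Suppose that $\mathcal C$ is principal. For the sequence in Proposition \ref{prop:walk}, the records of the $\alpha_i$ and the elements $y_i=\alpha_i^{-1}\alpha_{i+1}$ have size at most $\Sigma$, where $\Sigma$ is a fixed polynomial in the length of the input.
\end{lemma}

\begin{proof}
Put $J_i=\alpha_i^{-1}I$ and $\nu=[J_i:dI]\leq\Theta$. Then $\nu dI\subset\nu J_i\subset I$, so the Hermite normal form of $\nu J_i$ has entries at most $\nu d$. The element $y_i$ lies in $J_i$, so $\nu y_i$ is an integer vector of norm at most $\Theta^2$. The map $\psi$ is a $k\times k$ matrix modulo $q$.

By \eqref{eq:det}, the number $d\Delta(\alpha_i)$ is an integer. Moreover $\nu\alpha_i^{-1}\in\nu J_i\subset I$, so $d\Delta(\nu\alpha_i^{-1})=d\nu^m/\Delta(\alpha_i)$ is a nonzero integer. Hence $|\Delta(\alpha_i)|\leq d\Theta^m$. The lemma follows because $\log\Theta=48k^3\log\kappa$ is polynomial.
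\end{proof}

\begin{theorem}\label{thm:coset}
There is a deterministic algorithm, running in polynomial space on all inputs, that accepts every principal coset and rejects every coset that contains no isomorphism.
\end{theorem}

\begin{proof}
Carry out the preparation and start with the record of $\alpha=1$. Repeatedly guess an invertible $y\in J$ and apply \eqref{eq:update}. Abandon the computation if $y$ or the new record has size greater than $\Sigma$. Accept if $d|\delta|=1$ and $\psi(1)$ is an admissible class.

This nondeterministic procedure uses polynomial space. At all times it holds the record of some invertible element of $I$. So by Lemma \ref{lem:prep}(A) it can accept only if $\mathcal C$ contains an isomorphism. If $\mathcal C$ is principal, then the guesses $y_0,\dots,y_N$ lead to acceptance, by Lemmas \ref{lem:prep}(B) and \ref{lem:size}. Savitch's theorem makes the procedure deterministic.
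\end{proof}

Before returning to monoids, we note a consequence for the problems shown to be decidable in \cite{Sarkisyan} and \cite[Corollary 4]{GS}.

\begin{corollary}\label{cor:modules}
Given finitely generated abelian groups $A,A'$ with endomorphisms $T_1,\dots,T_r$ and $T'_1,\dots,T'_r$, one can decide in polynomial space whether there is an isomorphism $f:A\to A'$ with $fT_i=T'_if$ for all $i$. In particular, simultaneous conjugacy of integer matrices under $\mathrm{GL}_m(\Z)$ is in PSPACE, with $m$ and $r$ part of the input.
\end{corollary}

\begin{proof}
Generators of the group $\mathcal C=\{h\in\Hom(A,A'):hT_i=T'_ih\text{ for all }i\}$ can be computed in polynomial time. If $\mathcal C$ contains an isomorphism $f$, then $f^{-1}\mathcal C$ is the ring of endomorphisms that commute with all $T_i$, so $\mathcal C$ is principal. Now apply Theorem \ref{thm:coset}.
\end{proof}

\subsection{The complexity of the isomorphism problem}\label{sec:main}

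Combining the two parts of the method gives our main result.

\begin{theorem}\label{thm:main}
\begin{itemize}
\item[(A)] Isomorphism of two commutative monoids or semigroups, given by presentations with at most $n$ generators and total binary length $\ell$, can be decided deterministically in space $2^{O(n)}\ell^{O(1)}$. In particular the problem is in PSPACE for each fixed $n$.
\item[(B)] The isomorphism problems for finitely presented commutative monoids and for finitely presented commutative semigroups are EXPSPACE-complete. This holds for both unary and binary encoding.
\end{itemize}
\end{theorem}

\begin{proof}
Apply the algorithm of Theorem \ref{thm:coset} to the nonempty cosets of all templates from $M$ to $M'$, and then to those from $M'$ to $M$. Answer yes if some coset is accepted in each direction. The space bound follows from Proposition \ref{prop:reduction}.

If $M\cong M'$, then there is a principal coset in each direction, and the answer is yes. Conversely, if the answer is yes, then Proposition \ref{prop:reduction}(A) gives surjective homomorphisms $\varphi:M\to M'$ and $\varphi':M'\to M$. By Lemma \ref{lem:hopf} the map $\varphi'\varphi$ is injective, so $\varphi$ is an isomorphism. This proves (A), and hence membership in EXPSPACE.

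For hardness we use that the word problem is EXPSPACE-hard under unary encoding \cite{MM}. Consider an instance with words $a,b$. Adding one copy of a new generator to $a$, to $b$ and to both sides of every relation does not change the answer. We may therefore assume that all these words are nonzero. Let $M'$ be obtained from $M$ by adding the relation $a=b$. If $a\sim b$ then $M'=M$. If $M'\cong M$, then the quotient map $M\to M'$ is injective by Lemma \ref{lem:hopf}, and so $a\sim b$. As both presentations are also semigroup presentations, this proves (B).
\end{proof}

\begin{remark}\label{rem:marked}
Part (A) remains true if the isomorphism must send given words $b_1,\dots,b_t$ to given words $b'_1,\dots,b'_t$. Keep only the templates with $Wb_i\asymp b'_i$. Choose words $c'_i$ with $b'_i=Wb_i+c'_i$ in $M'$, and add the conditions $Zb_i-c'_i\in L'(Wb_i)$ to \eqref{eq:linear}. In the proof of Proposition \ref{prop:reduction}(B), replace $E$ by its submonoid fixing all the $b_i$. In particular, one can decide in exponential space whether two elements of $M$ lie in the same orbit of its automorphism group.
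\end{remark}

\section{Algorithms}\label{sec:alg}

Here we collect the steps of the decision procedure. Algorithm \ref{alg:coset} is the test of Theorem \ref{thm:coset} in its nondeterministic form. Algorithm \ref{alg:iso} calls its deterministic simulation, and it reuses the same space for all templates.

\begin{algorithm}[H]
\caption{Tests a coset $\mathcal C\subset\Hom(A,A')$}\label{alg:coset}
\begin{algorithmic}[1]
\Function{TestCoset}{$\mathcal C$}
\State Compute $S$, $I$, $\Delta$, $d$ and $q$ as in Section \ref{sec:prep}, rejecting if one of the steps fails.
\State Set $J=I$ and $\delta=1$, and let $\psi$ be reduction modulo $qI$.
\While{$d|\delta|\neq1$ or $\psi(1)$ is not admissible}
\State Guess $y\in S$ of size at most $\Sigma$. Reject unless $y$ is invertible and lies in $J$.
\State Replace $(J,\delta,\psi)$ by \eqref{eq:update}. Reject if its size exceeds $\Sigma$.
\EndWhile
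\State Accept.
\EndFunction
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[H]
\caption{Decides whether $M$ and $M'$ are isomorphic}\label{alg:iso}
\begin{algorithmic}[1]
\Function{TestIsomorphism}{$M,M'$}
\For{each of the directions $M\to M'$ and $M'\to M$}
\ForAll{templates in this direction}
\State Set up and solve the system \eqref{eq:support}--\eqref{eq:linear}.
\State If it is solvable, form the coset \eqref{eq:coset} and run \textsc{TestCoset} on it.
\EndFor
\State If no coset was accepted in this direction, return ``not isomorphic''.
\EndFor
\State Return ``isomorphic''.
\EndFunction
\end{algorithmic}
\end{algorithm}

\section{Examples}\label{sec:ex}

The first example illustrates the linear system of Section \ref{sec:hom}. The second shows why the records of Section \ref{sec:coset} are needed.

\subsection{An isomorphism that does not permute the generators}

Consider the following pair, taken from \cite{HRS}:
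\[
M=\langle x_1,x_2\mid x_1=2x_1+2x_2\rangle,\qquad M'=\langle x'_1,x'_2\mid x'_1=2x'_1+3x'_2\rangle.
\]
In both monoids the class of the second generator is a single point, while $F(x_1)=F'(x'_1)=\{1,2\}$. We have $L(x_1)=\Z(1,2)$ and $L'(x'_1)=\Z(1,3)$. Hence $G(x_1)$ and $G'(x'_1)$ are infinite cyclic groups generated by $e_2$.

Take the template with $w_i=a_i=e_i$. Then $z_2=0$, and with $c_1=(1,2)$ the system \eqref{eq:linear} becomes $z_1+(1,2)\in\Z(1,3)$. Its only solution modulo $L'(x'_1)$ is $z_1=e_2$. This gives the homomorphism
\[
x_1\mapsto x'_1+x'_2,\qquad x_2\mapsto x'_2.
\]
The induced map of cyclic groups sends $e_2$ to $e_2$, so the coset consists of a single isomorphism. The same calculation works in the other direction, with $z_1=-e_2$, and therefore $M\cong M'$.

\subsection{Twelve generators and no short isomorphism}\label{ex:pell}

For an integer $2\times2$ matrix $T$, consider the four subgroups
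\[
K_1=\Z^2\times0,\quad K_2=0\times\Z^2,\quad K_3=\{(v,v)\},\quad K_4=\{(v,Tv)\}
\]
of $\Z^4$. This is the usual encoding of a linear map by four subspaces. Present $\Z^4$ as a monoid with eight generators. Let $M_T$ be obtained by adding generators $t_1,\dots,t_4$ and, for each $j$, the relations
\[
(j+1)t_j=jt_j\qquad\text{and}\qquad t_j+v=t_j\quad\text{for $v$ in a basis of }K_j.
\]
The group of units of $M_T$ is $\Z^4$. The stabilizer of $t_j$ in this group is exactly $K_j$. To see this, map $M_T$ to $(\Z^4/K_j)\cup\{\infty\}$ by sending $t_j$ to $0$ and the other $t_i$ to the absorbing element $\infty$.

The indecomposable elements form the four classes $t_j+\Z^4$. These classes are distinguished by the fact that $j$ is the least $r$ with $(r+1)t_j\asymp rt_j$. Hence an isomorphism $M_T\to M_{T'}$ maps each $K_j$ onto $K'_j$. On the units it must therefore be $(v,w)\mapsto(gv,gw)$, with $g\in\mathrm{GL}_2(\Z)$ and $gT=T'g$. Conversely, each such $g$ defines an isomorphism.

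We choose $T$ and $T'$ from a family of quadratic orders with large units, studied by Lagarias \cite{Lagarias}. The units of $\Z[\sqrt5]$ are $\pm\varepsilon^j$, where $\varepsilon=2+\sqrt5$. By the binomial theorem, the coefficient of $\sqrt5$ in $\varepsilon^j$ has the same $5$-adic valuation as $j$. So the units of the ring $O=\Z+5^\nu\sqrt5\,\Z$ are the $\pm\varepsilon^j$ with $5^\nu\mid j$. Put $j_0=(5^\nu-1)/2$ and $O'=\varepsilon^{j_0}O$. Both $O$ and $O'$ lie between $5^\nu\Z[\sqrt5]$ and $\Z[\sqrt5]$. In their Hermite bases, multiplication by $5^\nu\sqrt5$ is therefore given by matrices $T$ and $T'$ with $O(\nu)$ digits.

The conjugating matrices $g$ represent the $O$-linear isomorphisms $O\to O'$. These are the multiplications by $\pm\varepsilon^j$ with $j\equiv j_0\pmod{5^\nu}$, and every such $j$ has $|j|\geq j_0$. Thus $M_T$ and $M_{T'}$ are isomorphic and have presentations of length $O(\nu)$. Yet every isomorphism sends some generator to an element that cannot be written as a word with fewer than $\Omega(5^\nu)$ binary digits.

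\section{Conclusion}\label{sec:concl}

We have shown that the isomorphism problem for finitely presented commutative semigroups belongs to the same complexity class as their word problem, and is complete for it. The exponential factor in our space bound comes entirely from computing divisibility and the groups $G(a)$. The arithmetic part of the problem, for which the earlier solution relied on general algorithms for arithmetic groups, needs only space polynomial in the description of these groups.

Our procedure is meant to locate the problem in the complexity hierarchy, and we make no claim about its practical efficiency. We have also not shown that the PSPACE bounds in Corollary \ref{cor:modules}, or in Theorem \ref{thm:main}(A) for fixed $n$, are optimal. The walk of Proposition \ref{prop:walk} may be exponentially long, and it would be interesting to know whether it can always be replaced by a certificate of polynomial size.

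\appendix
\section*{Appendix: Proof of Proposition \ref{prop:walk}}
\setcounter{section}{1}
\setcounter{theorem}{0}
\setcounter{equation}{0}

We work in the semisimple real algebra $S_\R=S\otimes\R=\R^k$. Its group of invertible elements is $S_\R^\times$, and $b_1,\dots,b_k$ is the standard basis of $I$. Let $\op{x}$ be the operator norm of left multiplication by $x$. This norm is submultiplicative, and \eqref{eq:kappa} gives
\[
\op{x}\leq\kappa\|x\|\qquad\text{and}\qquad\|x\|\leq\kappa\op{x}.
\]
Throughout we set $\beta=\kappa^{16k}$, so that $\Theta=\beta^{3k^2}$.

The plan is to join a small element to $\alpha_*^{-1}$ by a path $g$ in $S_\R^\times$, to correct the path so that the lattices $gI$ never degenerate, and then to round. We begin by attaching a small idempotent to each right ideal. The formula is the classical averaging over dual bases (see \cite{Higman}).

\begin{lemma}\label{lem:idem}
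For each right ideal $V$ of $S_\R$ there is an element $\pi_V\in V$ such that $\pi_Vv=v$ for all $v\in V$ and $\op{\pi_V}\leq\kappa^{6k}$. It depends continuously on the orthogonal projection onto $V$.
\end{lemma}

\begin{proof}
Let $\tau(x)$ be the trace of left multiplication by $x$. The symmetric form $\tau(xy)$ is nondegenerate because $S$ is semisimple. Let $b_1^*,\dots,b_k^*$ be the dual basis for this form.

Left multiplication by $db_i$ has an integer matrix, by \eqref{eq:order}. Hence $d^2\tau(b_ib_j)$ is an integer, of absolute value at most $d^2k\kappa^2\leq\kappa^5$. By Cramer's rule the coordinates of $b_j^*$ are at most $d^2(k-1)!\,\kappa^{5(k-1)}\leq\kappa^{6k-4}$ in absolute value. Thus $\|b_j^*\|\leq\kappa^{6k-3}$.

Let $Q$ be the orthogonal projection onto $V$, and define
\[
\pi_V=\sum_{i=1}^kQ(b_i)\,b_i^*\in V.
\]
This is linear in $Q$. We have $\|\pi_V\|\leq k\kappa\cdot\kappa^{6k-3}\leq\kappa^{6k-1}$, which gives the required bound.

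For $v\in S_\R$ put $c_{ij}=\tau(b_i^*vb_j)$. Then $vb_j=\sum_ic_{ij}b_i$ and $b_i^*v=\sum_jc_{ij}b_j^*$. In particular $\tau(v\sum_jb_jb_j^*)=\sum_jc_{jj}=\tau(v)$ for all $v$, and so $\sum_jb_jb_j^*=1$. If $v\in V$, then $vb_j\in V$ for each $j$, and
\[
\pi_Vv=\sum_{i,j}c_{ij}Q(b_i)b_j^*=\sum_jQ(vb_j)b_j^*=\sum_jvb_jb_j^*=v.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:component}
Every path component of $S_\R^\times$ contains an element $\omega$ with $\omega^2=1$ and $\op{\omega}\leq\kappa^{8k}$.
\end{lemma}

\begin{proof}
The algebra $S_\R$ is a product of matrix algebras over the reals, the complex numbers and the quaternions. The unit groups of the last two kinds of factors are connected. A component of $S_\R^\times$ is therefore specified by the signs of the determinants in the real factors.

Let $V$ be the sum of one minimal right ideal from each real factor in which the sign is negative. The element $\pi_V$ is idempotent and $\pi_VS_\R=V$. So it has rank one in these factors and it is zero in all the others. Then $\omega=1-2\pi_V$ lies in the given component. It satisfies $\omega^2=1$ and $\op{\omega}\leq1+2\kappa^{6k}\leq\kappa^{8k}$.
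\end{proof}

For $g\in S_\R^\times$ let $\lambda_1(g)\leq\dots\leq\lambda_k(g)$ be the successive minima of the lattice $gI$. That is, $\lambda_i(g)$ is the least $\lambda$ such that $gI$ contains $i$ independent vectors of norm at most $\lambda$. These are continuous functions of $g$. The next lemma provides the correction of the path.

\begin{lemma}\label{lem:retract}
There is a continuous map $g\mapsto\widehat g$ from $S_\R^\times$ to itself with the following properties.
\begin{itemize}
\item[(A)] Every nonzero vector of $\widehat gI$ has norm at least $1/2$.
\item[(B)] Every point of $S_\R$ is within distance $\beta^k$ of $\widehat gI$.
\item[(C)] If $\lambda_k(g)\leq\beta\lambda_1(g)$, then $\widehat g=g/\lambda_1(g)$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $g$, and choose independent vectors $v_1,\dots,v_k\in gI$ with $\|v_i\|=\lambda_i$. Call an index $i<k$ a \emph{gap} if $\lambda_{i+1}>\beta\lambda_i$. For a gap $i$, let $V_i$ be the span of the vectors of $gI$ whose norm is less than $\lambda_{i+1}$. It has the basis $v_1,\dots,v_i$. For $l\leq i$ and any $j$, the vector $dv_lb_j$ lies in $gI$ by \eqref{eq:order}. Its norm is at most $\kappa^2\lambda_i<\lambda_{i+1}$, so it lies in $V_i$. Hence $V_i$ is a right ideal.

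Define positive numbers $\sigma_1,\dots,\sigma_k$ by
\[
\sigma_1=1/\lambda_1,\qquad\sigma_{i+1}=\sigma_i\min\{1,\beta\lambda_i/\lambda_{i+1}\}.
\]
Then $\sigma_{i+1}=\sigma_i$ unless $i$ is a gap. Also $\sigma_{i+1}\lambda_{i+1}$ lies between $\sigma_i\lambda_i$ and $\beta\sigma_i\lambda_i$, so that
\begin{equation}\label{eq:sigma}
1\leq\sigma_i\lambda_i\leq\beta^{k-1}\qquad\text{for all }i.
\end{equation}
We set
\[
\widehat g=\gamma g,\qquad\text{where}\qquad\gamma=\sigma_k\cdot1+\sum_{i\text{ a gap}}(\sigma_i-\sigma_{i+1})\pi_{V_i}.
\]
Under the hypothesis of (C) there are no gaps, and so (C) holds.

Next we check continuity. The set of $g$ for which $i$ is a gap is open. If $g$ lies in this set and $g'$ is close to $g$, then the vectors $g'g^{-1}v_1,\dots,g'g^{-1}v_i$ have norm less than $\lambda_{i+1}(g')$. They therefore span $V_i(g')$. So $\pi_{V_i}$ is continuous on this open set, and it is bounded by Lemma \ref{lem:idem}. Its coefficient $\sigma_i-\sigma_{i+1}$ is continuous everywhere and vanishes outside the set. Hence $\gamma$ is a continuous function of $g$.

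List $0$, the gaps and $k$ as $0=i_0<i_1<\dots<i_r=k$. Let $U_j$ be the span of $v_1,\dots,v_{i_j}$, so that $U_0=0$ and $U_r=S_\R$. The numbers $\sigma_i$ are constant on each block $i_{j-1}<i\leq i_j$. For $v\in U_j$ we have $\pi_{U_l}v=v$ if $l\geq j$, and $\pi_{U_l}v\in U_l\subset U_{j-1}$ if $l<j$. The sum defining $\gamma$ then telescopes, and gives
\begin{equation}\label{eq:flag}
\gamma v\equiv\sigma_{i_j}v\pmod{U_{j-1}}\qquad\text{for all }v\in U_j.
\end{equation}
In particular left multiplication by $\gamma$ is bijective, so $\widehat g\in S_\R^\times$.

To prove (A), let $v\in gI$ be nonzero. Choose $j$ with $v\in U_j\setminus U_{j-1}$, and put $p=i_{j-1}$. We claim that $\operatorname{dist}(v,U_{j-1})\geq\lambda_{p+1}/2$. This is clear if $p=0$. Otherwise $p$ is a gap. By subtracting an integer combination of $v_1,\dots,v_p$ from $v$, we get a vector of $gI$ outside $V_p$ of norm at most $\operatorname{dist}(v,U_{j-1})+p\lambda_p/2$. This norm is at least $\lambda_{p+1}$, while $p\lambda_p\leq\beta\lambda_p<\lambda_{p+1}$. The claim follows. Now \eqref{eq:flag} and \eqref{eq:sigma} give
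\[
\|\gamma v\|\geq\operatorname{dist}(\gamma v,U_{j-1})=\sigma_{p+1}\operatorname{dist}(v,U_{j-1})\geq1/2.
\]

To prove (B), let $x\in U_j$. Modulo $U_{j-1}$ we can write $x\equiv\sum_it_i\sigma_iv_i$, where $i$ runs over the $j$-th block. Let $m_i$ be an integer nearest to $t_i$. By \eqref{eq:flag},
\[
x-\sum_im_i\gamma v_i-\sum_i(t_i-m_i)\sigma_iv_i\in U_{j-1}.
\]
The first sum lies in $\widehat gI$, and the second has norm at most $\frac12\sum_i\sigma_i\lambda_i$. Applying this successively for $j=r,\dots,1$ shows that every point is within $k\beta^{k-1}/2\leq\beta^k$ of $\widehat gI$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:walk}]
By Lemma \ref{lem:component} there is a path in $S_\R^\times$ from an element $\omega$ to $\alpha_*^{-1}$, where $\omega^{-1}=\omega$ and $\op{\omega}\leq\kappa^{8k}$. The successive minima of $\omega I$ lie in $[\kappa^{-8k},\kappa^{8k}]$. Those of $\alpha_*^{-1}I$ lie in $[1,d]$, by \eqref{eq:order}. Thus Lemma \ref{lem:retract}(C) applies at both ends of the path. By uniform continuity we can choose points $\omega=g_1,g_2,\dots,g_N=\alpha_*^{-1}$ on the path such that
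\[
\op{\widehat g_i\,\widehat g_{i+1}^{\,-1}}\leq2\qquad\text{for }1\leq i<N.
\]

Put $R=2\kappa\beta^k$. For $i=1,\dots,N$, use Lemma \ref{lem:retract}(B) to choose $\alpha_i\in I$ with $\|\widehat g_i\alpha_i-R\cdot1\|\leq\beta^k$. The element $\xi_i=R^{-1}\widehat g_i\alpha_i$ satisfies $\op{\xi_i-1}\leq1/2$. It is therefore invertible, with $\op{\xi_i}\leq2$ and $\op{\xi_i^{-1}}\leq2$. Hence $\alpha_i$ is invertible, and
\begin{equation}\label{eq:alpha}
\alpha_i=R\,\widehat g_i^{\,-1}\xi_i.
\end{equation}
Set $\alpha_0=1$ and $\alpha_{N+1}=\alpha_*$.

We first bound the moves. From \eqref{eq:alpha} we obtain
\begin{align*}
\op{\alpha_0^{-1}\alpha_1}&=R\lambda_1(\omega)\op{\omega\xi_1}\leq2R\beta,\\
\op{\alpha_i^{-1}\alpha_{i+1}}&=\op{\xi_i^{-1}\widehat g_i\,\widehat g_{i+1}^{\,-1}\xi_{i+1}}\leq8\qquad(1\leq i<N),\\
\op{\alpha_N^{-1}\alpha_{N+1}}&=\frac{\op{\xi_N^{-1}}}{R\lambda_1(\alpha_*^{-1})}\leq1.
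\end{align*}
In every case the Euclidean norm is at most $2\kappa R\beta=4\kappa^2\beta^{k+1}\leq\beta^{k+2}\leq\Theta$.

It remains to bound the indices. For $i=0$ and $i=N+1$ the index is at most $d^k\leq\Theta$, by \eqref{eq:order}. For $1\leq i\leq N$ we have $\alpha_i^{-1}I=R^{-1}\xi_i^{-1}\widehat g_iI$. By Lemma \ref{lem:retract}(A), distinct points of this lattice are at distance at least $1/(4R)$. The index $[\alpha_i^{-1}I:dI]$ is the number of its points in $[0,d)^k$. Divide this cube into half-open cubes of side $1/(4Rk)$. Each of them contains at most one lattice point, and therefore
\[
[\alpha_i^{-1}I:dI]\leq(4Rdk)^k\leq(8\kappa^3\beta^k)^k\leq\beta^{k(k+1)}\leq\Theta.\qedhere
\]
\end{proof}

\end{document}
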